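\documentclass[11pt]{article}
\usepackage[a4paper,margin=1.15in]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\scal}[1]{\langle #1\rangle}
\newcommand{\vn}[1]{|\!|\!|#1|\!|\!|}

\title{Dalang's condition without positivity:\\ stochastic heat equations with arbitrary homogeneous noise}
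\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In \cite{Dal} the nonlinear stochastic heat equation was solved for noises whose spatial covariance is a nonnegative measure. Beyond this class the nonlinear theory has been confined to special examples, such as the one-dimensional rough noise of \cite{HHLNT,Ger}. We give a criterion that applies to every spatially homogeneous Gaussian noise that is white in time, in every dimension. It is a double integral of the spectral measure. It is sufficient for the regularised equations to converge to a H\"older continuous It\^o solution, it is necessary for uniform H\"older bounds, and it determines the H\"older exponent. In dimension one, and for the linear equation in all dimensions, we obtain exact criteria without any H\"older assumption. The nonlinear equation with anisotropic fractional noise is solved in the optimal range of Hurst parameters as a corollary.
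\end{abstract}

\section{Introduction}

Let $\dot W$ be a centred Gaussian noise on $[0,1]\times\R^d$ with formal covariance
\[
\E\big(\dot W(t,x)\dot W(s,y)\big)=\delta(t-s)R(x-y),\qquad R(x)=\int_{\R^d}e^{i\xi\cdot x}\mu(d\xi),
\]
where the spectral measure $\mu\neq0$ is nonnegative, symmetric, and tempered. We study the It\^o equation
\begin{equation}\label{eq:SHE}
\partial_tu=\Delta u+\sigma(u)\dot W,\qquad u_0=\psi,
\end{equation}
and ask for which $\mu$ it can be solved. If $R$ is a nonnegative measure, the answer is Dalang's condition $\int\scal{\xi}^{-2}\mu(d\xi)<\infty$, where $\scal{\xi}^2=1+|\xi|^2$; see \cite{Dal,PZ}, and \cite{SS} for H\"older regularity. Positivity of $R$ lets one bound a stochastic integral by the size of its integrand. Without it the oscillations of the integrand matter as well, and Dalang's condition is no longer sufficient.

The example that has been studied most is $d=1$ with $\mu(d\xi)=|\xi|^{2\gamma}d\xi$, or its periodic version. Here Dalang's condition reads $\gamma<\frac12$, whereas the equation is solved only for $\gamma<\frac14$: see \cite{BJQ} for affine $\sigma$, \cite{HHLNT,HW} for nonlinear $\sigma$, and \cite{Ger} for a short treatment by the variational approach and $L^p$-theory. In this example an integrand needs $\gamma$ derivatives, and the solution has almost $\frac12-\gamma$. At $\gamma=\frac14$ the variance of the second Picard iterate diverges, with consequences explored in \cite{Hai,GT,DG}. For other singular covariances that change sign, the results known to us concern $\sigma(u)=u$, where the chaos expansion is explicit. A class of subadditive spectral densities in $d=1$ is treated in \cite{HLN}. Anisotropic fractional noise is treated in \cite{Chen}, and its exact range was found in \cite{ChenHu}; see also \cite{LHW}. The stochastic estimates of regularity structures \cite{CH,HS} compare the covariance with an isotropic power law and do not give a criterion for general $\mu$.

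We show that the second Picard iterate is the only obstruction, for every $\mu$ and in every dimension. For $\kappa\in[0,1)$ set
\begin{equation}\label{eq:D}
\cD_\kappa(\mu)=\iint\frac{\mu(d\xi)\,\mu(d\eta)}{\scal{\xi}^{2}\,\scal{\xi+\eta}^{2-2\kappa}}.
\end{equation}
Up to constants, $\cD_0(\mu)$ is the variance of the second Wiener chaos in the case $\sigma(u)=u$, $\psi\equiv1$. Finiteness of $\cD_0$ takes the place of Dalang's condition. Finiteness of $\cD_\kappa$ takes the place of the strengthened condition $\int\scal{\xi}^{2\kappa-2}\mu(d\xi)<\infty$ of \cite{SS}, which it implies.

\begin{remark}
The measure $\mu$ need not have a density or any scaling or symmetry properties beyond $\mu(-A)=\mu(A)$. Equations on the torus are included, as the case in which $\mu$ is carried by a lattice.
\end{remark}

\subsection{The nonlinear equation}

Let $\cH$ be the real Hilbert space of $g\in L^2(\mu;\mathbb C)$ with $g(-\xi)=\overline{g(\xi)}$. Let $W$ be a cylindrical Wiener process on $\cH$ with respect to a complete filtration $(\cF_t)_{t\in[0,1]}$. Write $P_t=e^{t\Delta}$, with kernel $p_t$. For a predictable random field $f$ we set
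\[
\int_s^tP_{t-r}(f_r\,dW_r)(x)=\int_s^t(g_r,dW_r)_{\cH},\qquad g_r(\xi)=\int e^{-i\xi\cdot y}p_{t-r}(x-y)f_r(y)\,dy,
\]
provided that $\E\int_s^t\|g_r\|_\cH^2\,dr<\infty$. Random fields are always jointly measurable, and we write $\|v\|_p=\sup_x\|v(x)\|_{L^p(\Omega)}$. By $C_b^\infty$ we denote the functions that are bounded together with all their derivatives.

\begin{definition}
A mild solution of \eqref{eq:SHE} is a predictable random field $u$ with $\sup_t\|u_t\|_2<\infty$ such that, for every $(t,x)$, the integral below is defined and almost surely
\[
u_t(x)=P_t\psi(x)+\int_0^tP_{t-r}(\sigma(u_r)\,dW_r)(x).
\]
\end{definition}

A \emph{cutoff} is an even Borel function $m:\R^d\to[-1,1]$ that decays faster than every power. The noise $W^m$ is obtained by replacing $g_r$ with $mg_r$. Its spectral measure is $\mu_m=m^2\mu$, so its covariance is smooth and bounded, and \eqref{eq:SHE} driven by $W^m$ has a unique mild solution $u^m$ for Lipschitz $\sigma$ and bounded $\psi$. The notation $m\to1$ refers to any sequence of cutoffs converging pointwise to $1$. This covers both spatial mollification and spectral truncation.

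We also need the Taylor polynomials of the solution in the strength of the noise. For an $\cF_s$-measurable random field $v$, let $Z^0_{s,t}v=P_{t-s}v$ and
\begin{equation}\label{eq:Z}
Z^{j+1}_{s,t}v=\int_s^tP_{t-r}\Big(\frac1{j!}\partial_\lambda^j\Big|_{\lambda=0}\sigma\Big(\sum_{i=0}^j\lambda^iZ^i_{s,r}v\Big)\,dW_r\Big),\qquad S^n_{s,t}v=\sum_{j=0}^nZ^j_{s,t}v.
\end{equation}

The following two theorems are our main results.

\begin{theorem}\label{thm:main}
Suppose that $\cD_\kappa(\mu)<\infty$ for some $\kappa\in(0,1)$. Let $\sigma\in C_b^\infty$, let $\psi$ be bounded and measurable, and let $p\in[1,\infty)$.
\begin{enumerate}[(i)]
\item There is a mild solution $u$ of \eqref{eq:SHE}, with bounded moments of all orders, such that $\sup_t\|u_t^m-u_t\|_p\to0$ whenever $m\to1$.
\item The integrals \eqref{eq:Z} are defined for every $v$ with bounded moments of all orders, and for every $n\ge0$ there is a $C$ such that
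\[
\|u_t-S^n_{s,t}u_s\|_p\le C(t-s)^{(n+1)\kappa/4},\qquad 0\le s\le t\le1.
\]
This determines $u$: if $(n+1)\kappa>4$ and $\tilde u$ is an adapted random field with bounded moments of all orders, $\tilde u_0=\psi$, and $\|\tilde u_t-S^n_{s,t}\tilde u_s\|_1=o(t-s)$ uniformly in $s$, then $\tilde u$ is a modification of $u$.
\item If $u'$ is the solution with initial condition $\psi'$, then $\E(u_t-u'_t)^+\le P_t(\psi-\psi')^+$.
\item If $\psi$ is $\kappa$-H\"older continuous, then
\[
\|u_t(x)-u_s(y)\|_{L^p(\Omega)}\le C\big(|t-s|^{1/2}+|x-y|\big)^\kappa,
\]
and the same bound holds for $u^m$, uniformly in $m$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:converse}
Let $\sigma\in C_b^\infty$ and $\psi\equiv z$, where $\sigma(z)\sigma'(z)\neq0$. Let $\alpha\in(0,1]$, and suppose that along some sequence $m\to1$ one has
\[
\sup_m\E|u_t^m(0)-z|\le Ct^{\alpha/2},\qquad t\in[0,1].
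\]
Then $\cD_\kappa(\mu)<\infty$ for every $\kappa<\alpha$.
\end{theorem}

Thus, for such $\sigma$ and $\psi$, the approximations are uniformly H\"older continuous if and only if $\cD_\kappa(\mu)<\infty$ for some $\kappa>0$. In that case they converge, and the supremum of the admissible exponents is $\sup\{\kappa:\cD_\kappa(\mu)<\infty\}$.

The difficulty is that, in general, $u$ has far fewer derivatives than a bound on the stochastic integral in terms of H\"older or Sobolev norms would demand. The integral of $\sigma(u)$ exists because the fine oscillations of $u$ at distant points are nearly uncorrelated. We therefore do not set up a fixed point problem. The proof has two ingredients.
\begin{enumerate}[(1)]
\item \emph{All diagrams are controlled by one.} Moments of $Z^jv$ are sums of Feynman diagrams. We bound each of them in terms of the diagram with two lines, using no pointwise information on $R$ and no power of room at high frequencies (Lemmas \ref{lem:induction} and \ref{lem:ground}). The decomposition according to the largest time gap is in the spirit of Hepp's sectors \cite{Hepp}.
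\item \emph{From polynomials to the solution.} The maps $S^n_{s,t}$ form an approximate flow. We compare it with the regularised flow by repeated halving of the time step. This device is due to Davie \cite{Dav} in the theory of rough differential equations, as is the notion of solution in Theorem \ref{thm:main} (ii); see also \cite{Bai}, and \cite{JK} for Taylor expansions of SPDEs. The stability needed in this argument comes from the classical $L^1$ contraction of scalar It\^o equations, whose constant does not depend on the noise.
\end{enumerate}

\begin{remark}
We record what is not proved. Uniqueness is shown in the class described in (ii), which contains the limits of all cutoffs; we do not claim it among all mild solutions. We assume more of $\sigma$ than \cite{Dal,HHLNT,Ger} do in their settings. Finally, for $d\ge2$ and nonlinear $\sigma$ we leave open the borderline case in which $\cD_0$ is finite but no $\cD_\kappa$ with $\kappa>0$ is. Theorem \ref{thm:converse} excludes uniform H\"older bounds in that case.
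\end{remark}

\subsection{The linear equation}

For the parabolic Anderson model the criterion holds with $\kappa=0$. General affine $\sigma$ with $\sigma'\ne0$ reduce to this case by shifting $u$ and rescaling $\mu$.

\begin{theorem}\label{thm:linear}
Let $\sigma(u)=u$. If $\cD_0(\mu)<\infty$ and $\psi$ is bounded and measurable, then \eqref{eq:SHE} has a unique mild solution that is measurable with respect to $W$. It has bounded moments of all orders, and $\sup_t\|u^m_t-u_t\|_p\to0$ as $m\to1$ for every $p<\infty$. If $\cD_0(\mu)=\infty$, then there is no mild solution with $\psi\equiv1$.
\end{theorem}

\subsection{Examples}

If $R$ is a nonnegative measure, then $\int\scal{\xi+\eta}^{2\kappa-2}\mu(d\eta)$ is largest at $\xi=0$, and \eqref{eq:D} reduces to the conditions of \cite{Dal,SS}. In dimension one there is no borderline case, and we get a complete dichotomy for the nonlinear equation.

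\begin{corollary}\label{cor:1d}
Let $d=1$, let $\sigma$ and $\psi$ be as in Theorem \ref{thm:converse}, and let $m\to1$. If
\begin{equation}\label{eq:1d}
\sum_{n\in\Z}\frac{\mu([n,n+1))^2}{\scal{n}^2}<\infty,
\end{equation}
then $\cD_\kappa(\mu)<\infty$ for all $\kappa<\frac14$, and $u^m$ converges locally uniformly in probability. If \eqref{eq:1d} fails, then no subsequence of $u^m$ is tight in $C([0,1]\times\R)$.
\end{corollary}

For the noise of \cite{Ger}, $\mu$ is a multiple of $\sum_n\scal n^{2\gamma}\delta_n$, and \eqref{eq:1d} is the condition $\gamma<\frac14$. The criterion cannot be expressed through the regularity of the noise. Indeed, $\mu=\sum_{j\ge1}2^j(\delta_{2^j}+\delta_{-2^j})$ gives the dyadic annuli the same mass as white noise does, up to constants, and yet it violates \eqref{eq:1d}.

\begin{corollary}\label{cor:frac}
Let $\mu(d\xi)=\prod_{i=1}^d|\xi_i|^{1-2H_i}d\xi$ with $H_i\in(0,1)$, and put $\kappa_0=\sum_iH_i-d+1$. If
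\begin{equation}\label{eq:frac}
\kappa_0>0\qquad\text{and}\qquad\min_iH_i>\tfrac14,
\end{equation}
then Theorem \ref{thm:main} applies with every $\kappa\in(0,\kappa_0)$. Otherwise $\cD_0(\mu)=\infty$.
\end{corollary}

Condition \eqref{eq:frac} is the one found in \cite{ChenHu} for the linear equation. To our knowledge, Corollary \ref{cor:frac} is the first result for nonlinear $\sigma$ when $d\ge2$ and some $H_i<\frac12$. For instance, if $d=2$ and $(H_1,H_2)=(0.3,0.75)$, then the noise is rougher than white by $0.2$ derivatives in the first direction, while $\kappa_0=0.05$.

\section{Proofs}

We first collect some elementary facts. For a symmetric signed measure $\nu$, a fixed $\kappa\in(0,1)$, and $h,\tau\in(0,1]$, define
\[
B_\nu(h)=h\iint\frac{e^{-h|\xi+\eta|^2}}{h^{-1}+|\xi|^2+|\eta|^2}\,|\nu|(d\xi)|\nu|(d\eta),\qquad[\nu]_\tau^2=\sup_{h\le\tau}\Big(\frac\tau h\Big)^\kappa B_\nu(h).
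\]
The quantity $[\nu]_\tau$ is homogeneous of degree one in $\nu$ and increasing in $|\nu|$, and
\begin{equation}\label{eq:decay}
[\nu]_{\tau'}\le(\tau'/\tau)^{\kappa/2}[\nu]_\tau,\qquad\tau'\le\tau.
\end{equation}
The parabolic rescaling that maps $[0,\tau]$ to $[0,1]$ replaces a covariance $R$ by $\tau R(\sqrt\tau\,\cdot)$. It replaces $B_\nu(h)$ by $B_\nu(\tau h)$, and so the rescaled measure $\nu'$ has $[\nu']_1=[\nu]_\tau$.

\begin{proposition}\label{prop:B}
The following hold.
\begin{enumerate}[(i)]
\item $B_\nu(h)\lesssim h^\kappa\cD_\kappa(|\nu|)$, also for $\kappa=0$. In particular $[\nu]_\tau\lesssim\tau^{\kappa/2}\cD_\kappa(|\nu|)^{1/2}$.
\item Suppose that $B_\mu(h)\lesssim h^\alpha$ for small $h$. Then $\cD_\kappa(\mu)<\infty$ if $2\kappa<\alpha$, or if $\kappa<\alpha$ and $\int\scal\xi^{2\kappa-2}\mu(d\xi)<\infty$.
\item If $d=1$ and $\nu\ge0$, then
\[
B_\nu(h)\asymp h\sum_J\Big(\int_J(h^{-1}+\xi^2)^{-1/2}\nu(d\xi)\Big)^2,
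\]
where $J$ runs over the intervals $h^{-1/2}[n,n+1)$. Moreover, $B_\nu(h)\lesssim(h/t)^{1/2}B_\nu(t)$ for $h\le t$.
\end{enumerate}
\end{proposition}

\begin{proof}
Part (i) follows from $he^{-h|\xi|^2}\lesssim h^\kappa\scal\xi^{2\kappa-2}$.

In (ii), $\int_0^{h_0}h^{-1-\kappa}B_\mu(h)\,dh$ is finite for some $h_0>0$. Restricting to $h\scal{\xi+\eta}^2\in[h_0/2,h_0]$, we find that $\scal{\xi+\eta}^{2\kappa-2}(\scal\xi^2+\scal\eta^2)^{-1}$ is $\mu\otimes\mu$-integrable. This controls the region $|\eta|\le2|\xi|$ in \eqref{eq:D}. The remaining region contributes at most a multiple of $(\int\scal\xi^{2\kappa-2}d\mu)^2$. If $2\kappa<\alpha$, the last integral is finite, because $h^2\mu(|\xi|\le h^{-1/2})^2\lesssim B_\mu(h)$.

For (iii), let $g_h(\xi)=(h^{-1}+\xi^2)^{-1/2}$. The upper bound follows from $(h^{-1}+\xi^2+\eta^2)^{-1}\le g_h(\xi)g_h(\eta)$ and Young's inequality for sequences. For the lower bound keep only $\xi\in J$, $\eta\in-J$. The last claim follows by the Cauchy--Schwarz inequality, since $g_h\le g_t$ and each $J$ is covered by $O((t/h)^{1/2})$ of the intervals at scale $t$.
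\end{proof}

For a cutoff $m$, let $\Phi_{s,t}v$ be the value at time $t$ of the solution driven by $W^m$ that starts at time $s$ from an $\cF_s$-measurable $v$ with $\|v\|_2<\infty$. We write $\Phi^\lambda_{s,t}$ if the noise is $\lambda W^m$. Until further notice, $Z^j$ and $S^n$ are defined with $W^m$ in place of $W$, and $\sigma\in C_b^\infty$.

\begin{proposition}\label{prop:smooth}
Let $|\lambda|\le1$.
\begin{enumerate}[(i)]
\item $\E(\Phi^\lambda_{s,t}v-\Phi^\lambda_{s,t}v')^+\le P_{t-s}\E(v-v')^+$. In particular $\|\Phi^\lambda_{s,t}v-\Phi^\lambda_{s,t}v'\|_1\le\|v-v'\|_1$.
\item $\|\Phi^\lambda_{s,t}v-\sum_{j\le n}\lambda^jZ^j_{s,t}v\|_p\le C_m(\lambda^2(t-s))^{(n+1)/2}$, where $C_m$ depends on $m,n,p,\sigma$ but not on $v$.
\end{enumerate}
\end{proposition}

\begin{proof}
Both facts are classical. The difference of two solutions satisfies $dw=\Delta w\,dt+gw\,dW^m$ with a bounded predictable $g$. This linear equation preserves nonnegativity (cf.\ \cite{Kry}): apply It\^o's formula to $\int(w^-)^2\scal x^{-d-1}dx$, note that the noise contributes at most $\mu_m(\R^d)\sup|g|^2$ times the same quantity, and use Gronwall's lemma. Hence $w^+$ is bounded by the solution of the linear equation started from $(v-v')^+$, whose expectation solves the heat equation. This gives (i).

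Since the covariance is bounded, the Burkholder--Davis--Gundy and Minkowski inequalities give, for $p\ge2$,
\[
\Big\|\int_s^tP_{t-r}(f_r\,dW_r^m)\Big\|_p\le C_m(t-s)^{1/2}\sup_r\|f_r\|_p.
\]
Part (ii) follows from this by Taylor's formula and induction on $n$.
\end{proof}

\subsection{Diagram estimates}\label{sec:diagrams}

A \emph{diagram} $\Gamma$ with $k\ge1$ lines consists of finite sets $I_0,\dots,I_k$ and, for each line $l=1,\dots,k$, of the following data:
\begin{itemize}
\item a parent map $\pi_l:I_l\to I_{l-1}$ and two distinct elements $a_l,b_l\in I_{l-1}$;
\item a symmetric signed measure $\nu_l$ with finite moments of all orders, whose Fourier transform we denote by $R_l$;
\item a coefficient $c_l(s,x)$, $s\in\R$, $x\in(\R^d)^{I_{l-1}}$, measurable in $s$ and smooth in $x$.
\end{itemize}
One may think of $I_l$ as a set of particles that branch as time runs backwards. We write $P_h$ also for the heat semigroup on $(\R^d)^I$, and define operators on functions of time and space by
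\begin{gather*}
(M_l\varphi)(s,x)=R_l(x_{a_l}-x_{b_l})\,c_l(s,x)\,\varphi(s,x\circ\pi_l),\qquad(\cP_h\varphi)(s)=P_h\varphi(s-h),\\
\cK_r=\int_0^r\cP_h\,dh,\qquad T^r_\Gamma=M_1\cK_rM_2\cdots\cK_rM_k.
\end{gather*}
The integration variables $h$ are called \emph{gaps}. The diagrams formed by the lines $1,\dots,j$ and $j+1,\dots,k$ are denoted by $\Gamma_{\le j}$ and $\Gamma_{>j}$. For a function $w$ on $(\R^d)^{I_k}$ we put $w^\Gamma(x)=w(x\circ\pi_1\circ\dots\circ\pi_k)$.

The line $l$ is \emph{long} in $\Gamma$ if $a_l$ and $b_l$ have distinct ancestors $a,b$ in $I_0$. In that case we write $y_l(x)=x_a-x_b$. The first line is always long. A line $l\le j$ is long in $\Gamma$ if and only if it is long in $\Gamma_{\le j}$. A line $l>j$ that is long in $\Gamma$ is long in $\Gamma_{>j}$.

Throughout this subsection we assume $[\nu_l]_1\le1$ for all $l$. Let
\[
\zeta_h(y)=h^{-d/2}(1+|y|/\sqrt h)^{-d-1}.
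\]
On $(\R^d)^I$ the same symbol denotes the product of these kernels. One has $\zeta_h*\zeta_\rho\lesssim\zeta_\rho$ for $h\le\rho$, and therefore
\begin{equation}\label{eq:marginal}
\zeta_\rho*\big(g(y_l)\big)\lesssim(\zeta_\rho*g)(y_l)
\end{equation}
for $g\ge0$ and a long line $l$. A function $w\ge0$ is called \emph{$\rho$-moderate} if
\[
w(x')\le Cw(x)(1+|x-x'|^2/\rho)^C
\]
for some $C$ and all $x,x'$. It is then also $r$-moderate for $r\le\rho$. By the Gaussian decay of the heat kernel, if $w$ is $\rho$-moderate and $h\asymp\rho$, then
\begin{equation}\label{eq:smoothing}
|f|\le gw\quad\Longrightarrow\quad|\nabla^jP_hf|\lesssim\rho^{-j/2}\,w\,(\zeta_\rho*g).
\end{equation}
We write $\varphi\preceq_rw$ if $|\nabla^j\varphi(s,x)|\lesssim r^{-j/2}w(x)$ for every $j\ge0$, uniformly in $s$ and $x$. In what follows only the bounds with $j\le4k$ are used as hypotheses. The constants in the conclusions depend on those bounds, on the constants of moderation, on $d$ and $\kappa$, and on the combinatorial structure of $\Gamma$. They do not otherwise depend on the $\nu_l$.

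The coefficients are allowed to be random. In that case the absolute value of an expression containing $i$ of the $k$ coefficients is to be read as its $L^{k/i}(\Omega)$ norm. Apart from multiplication by coefficients, only deterministic linear operations occur below. So all the estimates remain valid, by the inequalities of H\"older and Minkowski.

We majorise the covariances by the following functions on $\R^d$:
\begin{gather*}
R_{l,h}=(1-h\Delta)^{-2}R_l,\qquad U_h=\Big(\sum_l\zeta_h*R_{l,h}^2\Big)^{1/2},\\
V_\rho=\int_0^\rho\zeta_\rho*U_h^2\,dh,\qquad Q_h=U_h+h^{(\kappa-1)/2}V_h^{1/2}.
\end{gather*}
We keep the same majorants when passing to subdiagrams.

\begin{lemma}\label{lem:Q}
For $h,\rho\in(0,1]$ the function $Q_h$ is $h$-moderate, and
\[
V_\rho\lesssim\rho^{\kappa-1},\qquad Q_h\lesssim h^{\kappa/2-1},\qquad\int_0^\rho\zeta_\rho*Q_h^2\,dh\lesssim V_\rho.
\]
\end{lemma}

\begin{proof}
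Moderation is inherited from $\zeta_h$. Since $\zeta_\rho\lesssim\zeta_\rho*p_\rho$, we have for $h\le\rho$
\[
\zeta_\rho*R_{l,h}^2\lesssim\sup P_\rho(R_{l,h}^2)\le\iint\frac{e^{-\rho|\xi+\eta|^2}}{(1+h(|\xi|^2+|\eta|^2))^2}\,|\nu_l|(d\xi)|\nu_l|(d\eta).
\]
For $\rho=h$ the right-hand side is at most $h^{-2}B_{\nu_l}(h)\le h^{\kappa-2}$. Its integral over $h\in[0,\rho]$ equals $\rho^{-1}B_{\nu_l}(\rho)\le\rho^{\kappa-1}$. This proves the first two bounds. For the third, use that $\zeta_\rho*V_h\lesssim V_\rho$ for $h\le\rho$ and that $h^{\kappa-1}$ is integrable.
\end{proof}

The next lemma is the main estimate. If a diagram has only one long line, that line can be integrated by parts. If it has two, no cancellation is needed, and the Cauchy--Schwarz inequality produces $V$.

\begin{lemma}\label{lem:induction}
Let $0<r\le\rho\le1$, let $w$ be $\rho$-moderate, and suppose that $\varphi\preceq_rw$ and $c_l\preceq_r1$ for all $l$.
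\begin{enumerate}[(a)]
\item Let $l$ be a long line. Suppose that $r=\rho$, or that $\Gamma$ has at least two long lines. Then for each fixed $\delta\in(0,1]$,
\[
|P_{\delta\rho}T^r_\Gamma\varphi|\lesssim Q_\rho(y_l)\,w^\Gamma.
\]
\item $|\cK_rT^r_\Gamma\varphi|\lesssim w^\Gamma$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use induction on $k$, proving first (a) and then (b). The hypotheses persist when $r$ and $\rho$ are both replaced by some $h\le r$. Hence (a), with $\delta=\frac12$, and \eqref{eq:smoothing} imply that for every long line $l$ and $h\le r$,
\begin{equation}\label{eq:block}
\cP_hT^h_\Gamma\varphi\preceq_hQ_h(y_l)\,w^\Gamma\lesssim h^{\kappa/2-1}w^\Gamma.
\end{equation}

\emph{Proof of (a) when only the first line is long.} Here $r=\rho$. Write $T^r_\Gamma\varphi=R_1(y_1)\chi$, where
\[
\chi(s,x)=c_1(s,x)\,(\cK_rT^r_{\Gamma_{>1}}\varphi)(s,x\circ\pi_1).
\]
If $k=1$, the operator $\cK_rT^r_{\Gamma_{>1}}$ is absent. Differentiating in $x_{a_1}$ amounts to translating all descendants of $a_1$ simultaneously. Such translations commute with the heat semigroup. They leave $R_l(x_{a_l}-x_{b_l})$ unchanged for $l\ge2$, because $a_l$ and $b_l$ have the same ancestor in $I_0$. The derivatives therefore fall only on the coefficients and on $\varphi$, and part (b) for $\Gamma_{>1}$ gives
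\[
|\nabla^j_{x_{a_1}}\chi|\lesssim r^{-j/2}w^\Gamma,\qquad j\le4.
\]
Now write $R_1(y_1)=(1-r\Delta_{x_{a_1}})^2R_{1,r}(y_1)$ and integrate by parts against the heat kernel. By \eqref{eq:marginal} and the Cauchy--Schwarz inequality,
\[
|P_{\delta r}(R_1(y_1)\chi)|\lesssim w^\Gamma\,(\zeta_r*|R_{1,r}|)(y_1)\lesssim w^\Gamma\,U_r(y_1)\le w^\Gamma\,Q_r(y_1).
\]

\emph{Proof of (a) when at least two lines are long.} Decomposing according to the largest gap, we have
\[
T^r_\Gamma\varphi=\sum_{j=1}^{k-1}\int_0^rT^h_{\Gamma_{\le j}}\varphi_{j,h}\,dh,\qquad\varphi_{j,h}=\cP_hT^h_{\Gamma_{>j}}\varphi.
\]
Fix $j$. There are two possibilities.

Suppose first that no line after $j$ is long in $\Gamma$. Then $\Gamma_{\le j}$ has at least two long lines, one of which is $l$. By \eqref{eq:block}, $\varphi_{j,h}\preceq_hh^{\kappa/2-1}w^{\Gamma_{>j}}$, and this weight is $\rho$-moderate. Part (a) for $\Gamma_{\le j}$, with the pair of scales $(h,\rho)$, yields
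\[
|P_{\delta\rho}T^h_{\Gamma_{\le j}}\varphi_{j,h}|\lesssim h^{\kappa/2-1}Q_\rho(y_l)\,w^\Gamma,
\]
and we can integrate in $h$.

Suppose next that some line after $j$ is long in $\Gamma$. Since the first line is long too, we can choose lines $l'\le j<l''$, both long in $\Gamma$, such that $l\in\{l',l''\}$. By \eqref{eq:block}, $\varphi_{j,h}\preceq_hQ_h(y_{l''})w^{\Gamma_{>j}}$, and this weight is $h$-moderate. Part (a) for $\Gamma_{\le j}$, with the pair of scales $(h,h)$, yields
\[
|P_{\delta h/2}T^h_{\Gamma_{\le j}}\varphi_{j,h}|\lesssim Q_h(y_{l'})\,Q_h(y_{l''})\,w^\Gamma.
\]
Apply $P_{\delta\rho-\delta h/2}$ and integrate in $h$. By \eqref{eq:smoothing}, the Cauchy--Schwarz inequality, \eqref{eq:marginal}, and Lemma \ref{lem:Q}, the result is bounded by a multiple of
\begin{align*}
w^\Gamma\int_0^\rho\zeta_\rho*\big(Q_h(y_{l'})Q_h(y_{l''})\big)\,dh&\lesssim w^\Gamma\,V_\rho(y_{l'})^{1/2}V_\rho(y_{l''})^{1/2}\\
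&\lesssim w^\Gamma\rho^{(\kappa-1)/2}V_\rho(y_l)^{1/2}\le w^\Gamma Q_\rho(y_l).
\end{align*}

\emph{Proof of (b).} There is now one more gap, in front of the first line. Decomposing again according to the largest gap,
\[
\cK_rT_\Gamma^r\varphi=\int_0^r\cP_hT^h_\Gamma\varphi\,dh+\sum_{j=1}^{k-1}\int_0^r\cK_hT^h_{\Gamma_{\le j}}\varphi_{j,h}\,dh.
\]
By \eqref{eq:block}, which is now available for $\Gamma$ itself, and by part (b) for $\Gamma_{\le j}$, each integrand is bounded by a multiple of $h^{\kappa/2-1}w^\Gamma$.
\end{proof}

In our application the coefficients are rough at the initial time. This is handled next.

\begin{lemma}\label{lem:ground}
Suppose that $c_l(s)=0$ for $s\notin(0,1]$ and that $|\nabla^jc_l(s)|\lesssim s^{-j/2}$ for $s\in(0,1]$ and $j\le4k$. Let $G_\Gamma=T^1_\Gamma1$. Then $|\cK_1G_\Gamma(1,x)|\lesssim1$ uniformly in $x$.
\end{lemma}

\begin{proof}
Put $\varphi^\theta_\Gamma=\int_\theta^1\cP_hG_\Gamma\,dh$, and put $\varphi^\theta_\emptyset(s)=\mathbf1_{s\ge\theta}$ for the diagram without lines. These functions vanish for $s<\theta$. We claim that for each fixed $\delta\in(0,1]$, uniformly in $t\in(0,1]$,
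\begin{equation}\label{eq:ground}
\mathbf1_{s\le t}\,\varphi_\Gamma^{\delta t}\preceq_{t}1.
\end{equation}
This is trivial for the empty diagram, and we proceed by induction on $k$.

Fix $s\in(0,1]$ and let $\theta=s/k$. In the integral defining $G_\Gamma(s)$, consider the first gap that exceeds $\theta$. If there is none, the last line is evaluated at a time at least $\theta$. Therefore
\[
G_\Gamma(s)=\sum_{j=1}^k\big(T^\theta_{\Gamma_{\le j}}\varphi^\theta_{\Gamma_{>j}}\big)(s).
\]
In the $j$-th term, $c_1,\dots,c_j$ and $\varphi^\theta_{\Gamma_{>j}}$ are evaluated only at times in $[\theta,s]$. We may set them to zero at all other times, after which they are all $\preceq_\theta1$. Lemma \ref{lem:induction} (a) gives
\[
|P_{\delta\theta/2}G_\Gamma(s)|\lesssim Q_{s/k}(y_1).
\]
For $s\le t$ and $h\in[\delta t,t]$, we conclude from \eqref{eq:smoothing} and \eqref{eq:marginal} that
\[
|\nabla^jP_hG_\Gamma(s)|\lesssim t^{-j/2}(\zeta_t*Q_{s/k})(y_1).
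\]
By the Cauchy--Schwarz inequality and Lemma \ref{lem:Q}, $\int_0^t\zeta_t*Q_{s/k}\,ds\lesssim(tV_t)^{1/2}\lesssim1$. This proves \eqref{eq:ground}.

Finally, with $\theta=1/(k+1)$, the same decomposition gives
\[
\cK_1G_\Gamma(1)=\varphi_\Gamma^\theta(1)+\sum_{j=1}^k\big(\cK_\theta T^\theta_{\Gamma_{\le j}}\varphi^\theta_{\Gamma_{>j}}\big)(1).
\]
Every term is bounded, by \eqref{eq:ground} and Lemma \ref{lem:induction} (b).
\end{proof}

\subsection{Taylor polynomials}

Fix $s<t$ and let $\tau=t-s$. \emph{Tree fields} are defined recursively: they are the random fields
\[
X_r=\int_s^rP_{r-r'}\big(c_{r'}X^1_{r'}\cdots X^i_{r'}\,dW^m_{r'}\big),\qquad r\in[s,t],
\]
where $i\ge0$, the children $X^1,\dots,X^i$ are tree fields, $m$ is a cutoff, and the coefficient $c$ is $\cF_s$-measurable. Each stochastic integral in $X$ is called a vertex, and has its own cutoff and coefficient. Coefficients are measured by the norms
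\[
\vn c_q=\max_{j\le q}\sup_{r\in(s,t]}(r-s)^{j/2}\|\nabla^jc_r\|_q,
\]
which we assume to be finite for all $q$.

\begin{proposition}\label{prop:tree}
Let $X$ be a tree field with $n$ vertices and coefficients $c^1,\dots,c^n$, and let $p<\infty$. Suppose that $|mm'|\mu\le\nu$ for any two of its cutoffs $m,m'$, equal or not. There are $q$ and $C$, depending only on $n,p,d,\kappa$, such that
\[
\|X_t\|_p\le C[\nu]_\tau^{n/2}\prod_{i=1}^n\vn{c^i}_q.
\]
Moreover, $\|X_t\|_2^2\le C[m\mu]_\tau[\mu]_\tau^{n-1}\prod_i\vn{c^i}_q^2$ for any cutoff $m$ occurring in $X$.
\end{proposition}

\begin{proof}
By scaling we may take $s=0$ and $t=1$. For a finite family $(X^i)_{i\in I}$ of tree fields, let
\[
F(r,x)=\E\Big(\prod_{i\in I}X_r^i(x_i)\Big|\cF_0\Big),
\]
with $F=1$ if $I$ is empty. If $I$ is not empty, apply It\^o's formula to the product of the martingales $r'\mapsto P_{r-r'}X^i_{r'}(x_i)$. It gives
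\[
F(r)=\sum_{\{a,b\}\subset I}\int_0^rP_{r-r'}\Big(x\mapsto R_{ab}(x_a-x_b)\,c^a_{r'}(x_a)\,c^b_{r'}(x_b)\,F_{ab}(r',x\circ\pi)\Big)\,dr'.
\]
The sum is over pairs of distinct elements. Here $c^a,m_a$ are the coefficient and cutoff at the root of $X^a$, and $R_{ab}$ is the Fourier transform of $m_am_b\mu$. The function $F_{ab}$ corresponds to the family in which $X^a$ and $X^b$ are replaced by their children. The map $\pi$ sends these children to their parents and fixes the other indices.

Let $p$ be even and start from $p$ copies of $X$. Each application of the identity uses up two vertices. Hence $\E(X_1(x)^p|\cF_0)$ is a finite sum of terms $\cK_1G_\Gamma(1,\cdot)$, in which $\Gamma$ has $k=np/2$ lines. Each term is linear in every $\nu_l=m_am_b\mu$ and in every coefficient. By Lemma \ref{lem:ground} and homogeneity, its $L^1(\Omega)$ norm is at most a constant times $\prod_l[\nu_l]_1\prod_i\vn{c^i}_{4k}^p$. This gives the first claim. For the second, note that $|\nu_l|\le\mu$ for all lines and $|\nu_l|\le|m|\mu$ for at least one.
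\end{proof}

\begin{lemma}\label{lem:S}
Let $\eps=[\mu_m]_\tau\le\Lambda$, and fix $n\ge0$, $j\ge1$, $p<\infty$. There are $q$ and $C$ with the following properties. They depend only on $\Lambda,n,j,p,d,\kappa$ and on the supremum norms of $\sigma$ and its derivatives.
\begin{enumerate}[(i)]
\item $\|Z^j_{s,t}v\|_p\le C(1+\|v\|_q)^q\eps^{j/2}$.
\item $\|S^n_{s,t}v-S^n_{s,t}v'\|_p\le C(1+\|v\|_q+\|v'\|_q)^q\|v-v'\|_q$.
\item If $[\mu]_1\le\Lambda$, then replacing the cutoff $m$ by $m'$ changes $S^n_{s,t}v$ by at most
\[
C(1+\|v\|_q)^q[(m-m')\mu]_1^{1/2}
\]
in the norm $\|\cdot\|_2$.
\item If $|v|\le K$ with $K\ge1$, and $r\in(s,t)$, then $\|S^n_{r,t}S^n_{s,r}v-S^n_{s,t}v\|_1\le CK^q\eps^{(n+1)/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:Z}, $Z^jv$ is a linear combination of tree fields with $j$ vertices, whose coefficients have the form $\sigma^{(i)}(P_{r-s}v)$. Write $Pv$ for $r\mapsto P_{r-s}v$. Since $\|\nabla^lP_hv\|_q\lesssim h^{-l/2}\|v\|_q$, the chain rule and H\"older's inequality show that for $f\in C_b^\infty$ and $i\ge0$ there is a $q'$ with
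\begin{equation}\label{eq:coef}
\vn{f(Pv)\,Pw_1\cdots Pw_i}_q\lesssim(1+\|v\|_{q'})^q\prod_{l\le i}\|w_l\|_{q'}.
\end{equation}
Thus (i) follows from Proposition \ref{prop:tree}. For (ii), change the coefficients one vertex at a time, and use \eqref{eq:coef} with $w_1=v-v'$. For (iii), change the cutoffs one vertex at a time, and use the second bound of Proposition \ref{prop:tree} with the cutoff $(m-m')/2$.

To prove (iv), set $v^\lambda=\sum_{j\le n}\lambda^jZ^j_{s,r}v$ for $\lambda\in[0,1]$, and
\[
\Theta(\lambda)=\sum_{j\le n}\lambda^j\big(Z^j_{r,t}v^\lambda-Z^j_{s,t}v\big).
\]
We have to bound $\Theta(1)$. Below, $C'$ is an exponent that may change from line to line. By (i) and \eqref{eq:decay}, $\|\partial_\lambda^iv^\lambda\|_{q}\lesssim K^{C'}\eps^{i/2}$ for all $i\ge0$ and $q$. By \eqref{eq:coef}, the coefficients of $Z^j_{r,t}v^\lambda$ are smooth functions of $\lambda$ in each norm $\vn\cdot_q$, and their $i$-th derivatives are $O(K^{C'}\eps^{i/2})$. Proposition \ref{prop:tree} and multilinearity show that $\Theta$ is smooth, with
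\[
\|\partial^i_\lambda Z^j_{r,t}v^\lambda\|_1\lesssim K^{C'}\eps^{(i+j)/2},\qquad\text{and hence}\qquad\|\partial_\lambda^{n+1}\Theta\|_1\lesssim K^{C'}\eps^{(n+1)/2}.
\]
On the other hand, $\Phi^\lambda_{r,t}\Phi^\lambda_{s,r}=\Phi^\lambda_{s,t}$, so both parts of Proposition \ref{prop:smooth} together give $\|\Theta(\lambda)\|_1\le C_m\lambda^{n+1}$. The derivatives of $\Theta$ at $0$ therefore vanish up to order $n$, and Taylor's formula concludes the proof.
\end{proof}

\subsection{Local approximation of the flow}

We now remove the dependence on $m$ from Proposition \ref{prop:smooth} (ii).

\begin{proposition}\label{prop:local}
Let $(n+1)\kappa>4$ and $[\mu_m]_{t-s}\le\Lambda$. There are $q$ and $C$, with the same dependencies as in Lemma \ref{lem:S}, such that for $K\ge1$ and every $\cF_s$-measurable $v$ with $|v|\le K$,
\[
\|\Phi_{s,t}v-S^n_{s,t}v\|_1\le CK^q[\mu_m]_{t-s}^{(n+1)/2}.
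\]
\end{proposition}

\begin{proof}
Let $e(\tau,K)$ be the supremum of the left-hand side over all intervals $[s,t]$ of length $\tau$ and all such $v$. Put $\eps=[\mu_m]_\tau$. Let $r$ be the midpoint of $[s,t]$, let $v_1=S^n_{s,r}v$, and let $\tilde v_1$ be $v_1$ truncated to $[-K-1,K+1]$. Since $|P_{r-s}v|\le K$,
\[
|v_1-\tilde v_1|\le(|v_1-P_{r-s}v|-1)^+\le|v_1-P_{r-s}v|^{n+1}.
\]
By Lemma \ref{lem:S} (i), every norm $\|v_1-\tilde v_1\|_p$ is therefore $O(K^{C'}\eps^{(n+1)/2})$ for some $C'$. Now decompose
\begin{align*}
\Phi_{s,t}v-S^n_{s,t}v={}&\big(\Phi_{r,t}\Phi_{s,r}v-\Phi_{r,t}\tilde v_1\big)+\big(\Phi_{r,t}\tilde v_1-S^n_{r,t}\tilde v_1\big)\\
&+\big(S^n_{r,t}\tilde v_1-S^n_{r,t}v_1\big)+\big(S^n_{r,t}S^n_{s,r}v-S^n_{s,t}v\big).
\end{align*}
By the $L^1$ contraction, the norm of the first term is at most $e(\tau/2,K)+\|v_1-\tilde v_1\|_1$. That of the second is at most $e(\tau/2,K+1)$. The last two are covered by Lemma \ref{lem:S} (ii) and (iv). Thus, for some $q$,
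\[
e(\tau,K)\le2e(\tau/2,K+1)+CK^q[\mu_m]_\tau^{(n+1)/2}.
\]
Iterating $i$ times and using \eqref{eq:decay},
\[
e(\tau,K)\le2^ie(2^{-i}\tau,K+i)+C\eps^{(n+1)/2}\sum_{l<i}(K+l)^q\,2^{l(1-(n+1)\kappa/4)}.
\]
The sum is $O(K^q)$. By Proposition \ref{prop:smooth} (ii), which is uniform in the initial condition, the first term is at most $C_m2^{i(1-(n+1)/2)}$. It tends to $0$ as $i\to\infty$.
\end{proof}

\subsection{Existence, uniqueness, and regularity}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Proposition \ref{prop:B} (i), $[\mu_m]_\tau\le[\mu]_\tau\lesssim\tau^{\kappa/2}$. All constants in this proof are independent of the cutoff. We write $\tau=t-s$.

\emph{Step 1: moments.} For a constant $z$, apply Proposition \ref{prop:local} and Lemma \ref{lem:S} (i) to the coefficient $\sigma(z+\cdot)$ with $v=0$. For every $A$ we get, taking $n$ large,
\[
\|(|\Phi_{s,t}z-z|-1)^+\|_1\le\|\Phi_{s,t}z-S^n_{s,t}z\|_1+\|S^n_{s,t}z-z\|_{n+1}^{n+1}\lesssim\tau^A,
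\]
uniformly in $z$. Proposition \ref{prop:smooth} (i) then shows that for any $v$,
\[
\|(\Phi_{s,t}v-z-1)^+\|_1\le\|(v-z)^+\|_1+C\tau^A.
\]
Using this on $N$ consecutive intervals of length $t/N$ gives $\|(u_t^m-\sup\psi-N)^+\|_1\lesssim N^{1-A}$. The lower tail is treated in the same way. Since $A$ is arbitrary, $\sup_{m,t}\|u_t^m\|_p<\infty$ for all $p$.

\emph{Step 2: unbounded initial conditions.} Let $v$ be $\cF_s$-measurable with bounded moments of all orders. Take a large $n'$, let $q$ be an exponent for which Proposition \ref{prop:local} and Lemma \ref{lem:S} (ii) hold with $n'$, and truncate $v$ at the level $K=\tau^{-1/q}$. The truncation error is smaller than every power of $\tau$, in every norm $\|\cdot\|_p$. Together with the $L^1$ contraction, this gives
\[
\|\Phi_{s,t}v-S^{n'}_{s,t}v\|_1\lesssim\tau^{(n'+1)\kappa/4-1}.
\]
Since $n'$ is arbitrary, Lemma \ref{lem:S} (i) shows that for every $n\ge0$,
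\begin{equation}\label{eq:L1}
\|\Phi_{s,t}v-S^n_{s,t}v\|_1\lesssim\tau^{(n+1)\kappa/4},
\end{equation}
with a constant depending on finitely many moments of $v$. If $v=u_s^m$, we can first interpolate the bound for $n'$ with the moment bounds of Step 1. The same argument then gives
\begin{equation}\label{eq:Lp}
\|u_t^m-S^n_{s,t}u_s^m\|_p\lesssim\tau^{(n+1)\kappa/4}.
\end{equation}

\emph{Step 3: convergence.} Fix $n$ with $A=(n+1)\kappa/4>1$, and two cutoffs $m,m'$. Apply \eqref{eq:L1} to $v=u_s^{m'}$ with each of the two cutoffs, and use Lemma \ref{lem:S} (iii) and the $L^1$ contraction for $m$. This gives
\[
\|u_t^m-u_t^{m'}\|_1\le\|u_s^m-u_s^{m'}\|_1+C\tau^A+C[(m-m')\mu]_1^{1/2}.
\]
Summing over $N$ equal steps,
\[
\sup_t\|u_t^m-u_t^{m'}\|_1\lesssim N^{1-A}+N[(m-m')\mu]_1^{1/2}.
\]
As $m,m'\to1$, dominated convergence gives $\cD_\kappa(|m-m'|\mu)\to0$, and so $[(m-m')\mu]_1\to0$. Hence $u^m$ is Cauchy in $\|\cdot\|_1$, uniformly in time, and by Step 1 also in $\|\cdot\|_p$. The limit $u$ does not depend on the sequence of cutoffs, and it has a predictable version. Part (iii) follows from Proposition \ref{prop:smooth} (i).

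\emph{Step 4: the limit is a mild solution.} Fix $(t,x)$. Let $g_r^m$ and $g_r$ be the Fourier transforms of $p_{t-r}(x-\cdot)\sigma(u_r^m)$ and $p_{t-r}(x-\cdot)\sigma(u_r)$. By It\^o's isometry,
\[
\E\int_0^t\|mg_r^m-m'g_r^{m'}\|_\cH^2\,dr=\E|u_t^m(x)-u_t^{m'}(x)|^2\to0.
\]
So $mg^m$ converges in $L^2(\Omega\times[0,t];\cH)$. For each $(r,\xi)$ we also have $m(\xi)g_r^m(\xi)\to g_r(\xi)$ in $L^2(\Omega)$. The limit is therefore $g$. Thus the stochastic integral of $\sigma(u)$ is defined and $u$ is a mild solution, which proves (i).

By Lemma \ref{lem:S} (i) and (iii), the same argument and induction on $j$ show that the integrals \eqref{eq:Z} driven by $W$ are defined, and that they are the limits of those driven by $W^m$. Lemma \ref{lem:S} (ii) allows us to pass to the limit in \eqref{eq:Lp}, which gives the bound in (ii).

\emph{Step 5: uniqueness.} Let $\tilde u$ be as in (ii). Compare $\tilde u_t$ successively with the Taylor polynomial at $\tilde u_s$ driven by $W$, with the one driven by $W^m$, with $\Phi_{s,t}\tilde u_s$, and with $u_t^m=\Phi_{s,t}u_s^m$. Use \eqref{eq:L1} and the $L^1$ contraction, and let $m\to1$. The result is
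\[
\|\tilde u_t-u_t\|_1\le\|\tilde u_s-u_s\|_1+o(\tau),
\]
uniformly in $s$. Summing over finer and finer partitions gives $\|\tilde u_t-u_t\|_1=0$.

\emph{Step 6: regularity.} It suffices to treat $u^m$. Suppose that for some $\beta\in(0,\kappa]$ and all $p$,
\begin{equation}\label{eq:incr}
\|u_t^m-P_{t-s}u_s^m\|_p\lesssim\tau^{\beta/2}.
\end{equation}
With $t_i=t-2^{-i}t$ we have
\[
u_t^m-P_t\psi=\sum_{i\ge1}P_{2^{-i}t}\big(u^m_{t_i}-P_{2^{-i}t}u^m_{t_{i-1}}\big).
\]
The increment of the $i$-th term between $x$ and $y$ has $L^p(\Omega)$ norm at most a multiple of $(2^{-i}t)^{\beta/2}\min\{1,|x-y|(2^{-i}t)^{-1/2}\}$. Summing, $u^m_t$ is $\beta$-H\"older in space with values in $L^p(\Omega)$. Together with \eqref{eq:incr} this gives the bound in (iv) with exponent $\beta$.

By \eqref{eq:Lp} with $n=0$, \eqref{eq:incr} holds with $\beta=\kappa/2$. To improve it to $\beta=\kappa$, it suffices by \eqref{eq:Lp} with $n=1$ to show that $\|Z^1_{s,t}v\|_p\lesssim\tau^{\kappa/2}$ for $v=u_s^m$. Split the integrand as $\sigma(P_{r-s}v)=\bar c+c_r$, where $\bar c=\sigma(P_\tau v)$. Since $v$ is $\frac\kappa2$-H\"older in every $L^q(\Omega)$, we have $\vn c_q\lesssim\tau^{\kappa/4}$. By Proposition \ref{prop:tree}, $c$ contributes $O(\tau^{\kappa/2})$.

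For $h\le\tau$, two integrations by parts show that the Fourier transform of $p_h(x-\cdot)\bar c$ at $\xi$ has $L^p(\Omega)$ norm $O((1+h|\xi|^2)^{-1})$. By the Burkholder--Davis--Gundy inequality, the squared $L^p(\Omega)$ norm of the contribution of $\bar c$ is at most a multiple of
\[
\int_0^\tau\!\!\int\frac{\mu(d\xi)\,dh}{(1+h|\xi|^2)^2}=\int\frac{\mu(d\xi)}{\tau^{-1}+|\xi|^2}\lesssim\tau^\kappa\int\scal\xi^{2\kappa-2}\mu(d\xi).
\]
The last integral is finite, as one sees by restricting $\xi$ in \eqref{eq:D} to a ball of positive measure.
\end{proof}

\subsection{Necessity}

Proposition \ref{prop:local} involves $B_{\mu_m}$ only at scales below $t-s$. It can therefore be used up to the first scale at which $B_{\mu_m}$ becomes too large, and at that scale the second chaos is visible in the solution.

\begin{lemma}\label{lem:lower}
Let $\sigma$ and $\psi\equiv z$ be as in Theorem \ref{thm:converse}, and fix $\kappa\in(0,1)$ and $\Lambda\ge1$. There are $b_0,c_0>0$, independent of $\mu$, $m$, and $t$, with the following property. If $b=B_{\mu_m}(t)\le b_0$ and $[\mu_m]_t^2\le\Lambda b$, then
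\[
\P\big(|u_t^m(0)-z|\ge c_0\sqrt b\big)\ge c_0.
\]
\end{lemma}

\begin{proof}
The variables $Y_j=(Z^j_{0,t}z)(0)$, $j=1,2$, belong to the first and second Wiener chaos respectively, and
\begin{align}
\E Y_2^2&=(\sigma\sigma')(z)^2\iint\int_{0<r<s<t}e^{-2(s-r)|\xi|^2-2(t-s)|\xi+\eta|^2}\,dr\,ds\,\mu_m(d\xi)\mu_m(d\eta)\notag\\
&\asymp\iint\frac{\mu_m(d\xi)\mu_m(d\eta)}{(t^{-1}+|\xi|^2)(t^{-1}+|\xi+\eta|^2)}\ge b.\label{eq:second}
\end{align}
By orthogonality, hypercontractivity, and the Paley--Zygmund inequality, there is a $c_1>0$ with $\P(|Y_1+Y_2|\ge c_1\sqrt b)\ge c_1$. By Proposition \ref{prop:local} and Lemma \ref{lem:S} (i),
\[
\E|u_t^m(0)-z-Y_1-Y_2|\lesssim[\mu_m]_t^{3/2}\lesssim b^{3/4}.
\]
For small $b_0$, Markov's inequality gives the claim with $c_0=c_1/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:converse}]
Fix $\kappa\in(0,\alpha)$. The function $B_{\mu_m}$ is continuous, and $B_{\mu_m}(h)\le h^2\mu_m(\R^d)^2$. Hence
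\[
t_m=\inf\{h\in(0,1]:B_{\mu_m}(h)\ge h^\kappa\}\wedge1
\]
is positive. If $t_m<1$, then $[\mu_m]_{t_m}^2=B_{\mu_m}(t_m)=t_m^\kappa$. If also $t_m^\kappa\le b_0$, then Lemma \ref{lem:lower} and the hypothesis give $c_0^2t_m^{\kappa/2}\le Ct_m^{\alpha/2}$. Consequently $t_*=\inf_mt_m>0$, and by Fatou's lemma $B_\mu(h)\le h^\kappa$ for $h\le t_*$.

For $t\le t_*$ we have $[\mu_m]_t\le t^{\kappa/2}$. With $Y_1$ as in the previous proof, Proposition \ref{prop:local} and Lemma \ref{lem:S} (i) give $\E|u_t^m(0)-z-Y_1|\lesssim t^{\kappa/2}$. Since $Y_1$ is Gaussian, the hypothesis now yields
\[
\int\frac{\mu_m(d\xi)}{t^{-1}+|\xi|^2}\asymp\E Y_1^2\lesssim t^\kappa.
\]
Letting $m\to1$, we find $\mu(|\xi|\le N)\lesssim N^{2-2\kappa}$ for large $N$. Thus $\int\scal\xi^{2\kappa'-2}\mu(d\xi)<\infty$ for all $\kappa'<\kappa$, and Proposition \ref{prop:B} (ii) gives $\cD_{\kappa'}(\mu)<\infty$.
\end{proof}

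\subsection{The linear equation}

\begin{proof}[Proof of Theorem \ref{thm:linear}]
Suppose that $\cD_0(\mu)<\infty$. Let $\beta^1,\beta^2,\dots$ be independent Brownian motions with generator $\Delta$. For a symmetric signed measure $\nu$ with $|\nu|\le\mu$, finite moments, and Fourier transform $R_\nu$, put
\[
A_t^\nu=\int_0^tR_\nu(y+\beta_r^1-\beta_r^2)\,dr.
\]
Computing in Fourier variables, we get, uniformly in $y\in\R^d$,
\begin{equation}\label{eq:A}
\E|A_t^\nu|^2\lesssim\iint\frac{|\nu|(d\xi)|\nu|(d\eta)}{(t^{-1}+|\xi|^2)(t^{-1}+|\xi+\eta|^2)}.
\end{equation}
By dominated convergence this tends to $0$ as $t\to0$, uniformly in $\nu$.

We deduce exponential integrability by the usual John--Nirenberg argument. Given $\theta>0$, choose $\tau$ such that $\P(|A_t^\nu|\ge\theta)\le\frac14$ for all $t\le\tau$, $y$, and $\nu$. The strong Markov property gives $\P(\sup_{t\le\tau}|A^\nu_t|\ge2\theta)\le\frac13$. Since $A^\nu$ is continuous, it then also gives $\P(\sup_{t\le\tau}|A_t^\nu|\ge2i\theta)\le3^{-i}$ for all $i$. Taking $\theta=1/(2b)$ and covering $[0,1]$ by intervals of length $\tau$, we obtain
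\[
\sup_{\nu,y}\sup_{t\le1}\E e^{b|A_t^\nu|}<\infty\qquad\text{for every }b>0.
\]

For cutoffs $m_1,\dots,m_p$, It\^o's formula and the Feynman--Kac formula give
\[
\E\prod_{i=1}^pu_t^{m_i}(x)=\E\Big(\prod_{i=1}^p\psi(x+\beta_t^i)\exp\sum_{i<j}\int_0^tR_{m_im_j\mu}(\beta_r^i-\beta_r^j)\,dr\Big).
\]
By H\"older's inequality all moments of $u^m$ are bounded uniformly. Taking $p=2$ and using \eqref{eq:A} for $\nu=m(m-m')\mu$ and $\nu=m'(m-m')\mu$,
\[
\sup_t\|u_t^m-u_t^{m'}\|_2^2\lesssim\cD_0(|m-m'|\mu)^{1/2}\to0.
\]
So $u^m$ converges in every $\|\cdot\|_p$. The limit is a mild solution by Step 4 of the proof of Theorem \ref{thm:main}.

Now let $\mu$ be arbitrary and let $u$ be any mild solution. For $m=\mathbf1_{|\xi|\le N}$ the noises $W^m$ and $W-W^m$ are independent. Taking conditional expectations in the equation shows that $\E(u|W^m)$ is a mild solution of the equation driven by $W^m$. It therefore equals $u^m$. If $u$ is measurable with respect to $W$, martingale convergence gives $u=\lim_Nu^m$, which proves uniqueness. If $\psi\equiv1$, then $Y_2$ from \eqref{eq:second}, with $t=1$, is the projection of $u_1^m(0)$ on the second chaos. Hence
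\[
\cD_0(\mu_m)\lesssim\E u_1^m(0)^2\le\E u_1(0)^2,
\]
and letting $N\to\infty$ gives $\cD_0(\mu)<\infty$.
\end{proof}

\subsection{The examples}

\begin{proof}[Proof of Corollary \ref{cor:1d}]
By Proposition \ref{prop:B} (iii), for each fixed $h$ the condition \eqref{eq:1d} is equivalent to $B_\mu(h)<\infty$. If it holds, then $B_\mu(h)\lesssim h^{1/2}$, and Proposition \ref{prop:B} (ii) gives $\cD_\kappa(\mu)<\infty$ for $\kappa<\frac14$. Locally uniform convergence follows from Theorem \ref{thm:main} (i) and (iv) and Kolmogorov's criterion.

Suppose that it fails, and take $\kappa=\frac12$. By Proposition \ref{prop:B} (iii) there is a universal $\Lambda$ such that $[\mu_m]_t^2\le\Lambda B_{\mu_m}(t)$ for all $m$ and $t$. Let $b_0,c_0$ be given by Lemma \ref{lem:lower}. By Fatou's lemma $B_{\mu_m}(h)\to\infty$ for each $h$, so there are times $t_m\to0$ with $B_{\mu_m}(t_m)=b_0$. Then
\[
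\P\big(|u^m_{t_m}(0)-u^m_0(0)|\ge c_0\sqrt{b_0}\big)\ge c_0,
\]
which rules out tightness along any subsequence.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:frac}]
By homogeneity, $B_\mu(h)=h^{2\kappa_0}B_\mu(1)$. Also, $\int\scal\xi^{2\kappa-2}\mu(d\xi)$ is finite if and only if $\kappa<\kappa_0$. Furthermore,
\[
B_\mu(1)=\int_0^\infty e^{-h}\prod_{i=1}^db_i(h)\,dh,\qquad b_i(h)=\iint_{\R^2}e^{-h(\xi^2+\eta^2)-(\xi+\eta)^2}|\xi\eta|^{1-2H_i}\,d\xi\,d\eta.
\]
The functions $b_i$ are decreasing. As $h\to0$, one has $b_i(h)\asymp h^{-(3-4H_i)^+/2}$, with an extra factor $\log(1/h)$ if $H_i=\frac34$. So $B_\mu(1)$ is infinite if some $H_i\le\frac14$, and finite if $\sum_i(3-4H_i)^+<2$.

Assume \eqref{eq:frac}. If at most one term of the last sum is positive, the sum is less than $2$ because $\min_iH_i>\frac14$. If at least two are positive, the sum is at most $4\sum_i(1-H_i)-2=2-4\kappa_0<2$. Hence $B_\mu(1)<\infty$, and Proposition \ref{prop:B} (ii) gives $\cD_\kappa(\mu)<\infty$ for all $\kappa\in(0,\kappa_0)$.

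Conversely, $\cD_0(\mu)<\infty$ implies Dalang's condition, which is $\kappa_0>0$. By Proposition \ref{prop:B} (i) it also implies $B_\mu(1)<\infty$, which forces $\min_iH_i>\frac14$.
\end{proof}

\end{document}
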